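\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amssymb, amsthm, mathtools, microtype}
\usepackage{hyperref}

\newtheorem*{vanishing}{Vanishing Theorem}
\newtheorem*{existence}{Existence Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem*{example}{Example}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Map}{Map}

\title{Mod $p$ homology growth of aspherical manifolds and the middle third}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We show that the mod $p$ $L^2$-Betti numbers of a closed aspherical $n$-manifold with virtually special fundamental group vanish in degree $k$ whenever $n>p(k-1)+2$. For $p=3$ this confines them to the middle third of the degrees, and we construct manifolds showing that all of the middle third occurs, up to one borderline case.
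\end{abstract}

\section{Introduction}
According to the Singer conjecture, the $L^2$-homology of a closed aspherical manifold lives in the middle dimension. For many fundamental groups there are also $L^2$-Betti numbers in characteristic $p$, which measure the growth of $\F_p$-homology in finite covers. Avramidi, Okun and Schreve used them in \cite{branched} to prove the conjecture for Gromov--Thurston branched covers of suitable degrees, and asked there for which primes their argument applies. In general these numbers need not be concentrated in the middle. For each odd $p$, the same authors found closed aspherical $7$-manifolds with $\F_p$-homology growth in degrees $3$ and $4$ \cite{modp,aos}, and products of those have growth in degree $3n/7$. This raises the question of what should replace the Singer conjecture at an odd prime. In this paper we prove a vanishing range for every $p$, and show that for $p=3$ it is within one dimension of being optimal.

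\subsection*{$L^2$-Betti numbers in characteristic $p$}
Let $G$ be a finitely generated, residually torsion-free nilpotent group and $\F$ a field. A bi-order on $G$ determines the Malcev--Neumann skew field $\F((G))$ of series with well-ordered support. Let $D=D_{\F G}$ be its smallest skew subfield containing $\F G$. By \cite{hughes}, different orders give the same $D$. For a finite complex $X$ with fundamental group $G$, put
\[
b^{(2)}_k(X;\F)=\dim_D H_k(X;D).
\]
We will use the following facts, for which see \cite[Sections 3 and 4]{aos} and \cite[Section 2]{branched}. These numbers can be computed using the skew field of any such group containing $G$. They are multiplicative in finite covers, so the definition extends to virtually residually torsion-free nilpotent groups. They are bounded below by the usual $L^2$-Betti numbers. Finally, $b_k^{(2)}(X;\F)$ is the infimum over finite covers $X'\to X$ of $b_k(X';\F)$ divided by the degree.

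\begin{example}
A group is \emph{special} if it is the fundamental group of a compact special cube complex \cite{hw}. Such groups embed in right-angled Artin groups, which are residually torsion-free nilpotent. Right-angled Coxeter groups are virtually special, and so are the fundamental groups of the branched covers in \cite{branched}.
\end{example}

\begin{vanishing}
Let $M$ be a closed aspherical $n$-manifold whose fundamental group is virtually residually torsion-free nilpotent. If $p$ is a prime, $k\geq 1$ and $n>p(k-1)+2$, then
\[
b_k^{(2)}(M;\F_p)=b_{n-k}^{(2)}(M;\F_p)=0.
\]
\end{vanishing}

For $p=3$, only the degrees $n/3<k<2n/3$ are left.

\begin{existence}
If $2k\leq n\leq 3k-2$, then there is a closed aspherical $n$-manifold $M$, whose fundamental group embeds in a right-angled Artin group, with
\[
b_k^{(2)}(M;\F_3)>0.
\]
For every odd prime $p$ and every even $d\geq4$, there is such a manifold of dimension at most $\frac32d+1$ with $b_d^{(2)}(M;\F_p)>0$.
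\end{existence}

\begin{remark}
For $p=3$ and $k\leq n/2$, the one case we do not decide is $n=3k-1$. For $p\geq5$ we do not know what happens between degrees roughly $n/p$ and $n/3$. We make no claim that our examples are negatively curved.
\end{remark}

\begin{remark}
The vanishing theorem combines the Steenrod power construction and Smith theory with the fact that $D\otimes_{\F}D$ is a flat $\F G$-module. For free groups, the vanishing of $\operatorname{Tor}_{>0}^{\F G}(D,D)$ is classical \cite{bd}. Our proof of flatness repeatedly expands elements of $D$ in Laurent series, a device used by Hughes \cite{hughes} and Kielak \cite{kielak}. Using the fat diagonal to improve an estimate has a counterpart in the Borsuk--Ulam theorem of Cohen and Lusk \cite{cl}. The existence theorem follows the plan of \cite{aos}, which is to thicken a graph product of large finite groups and then reflect. The new step is to push the dimension of the thickening down to the end of the metastable range.
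\end{remark}

\section{Homology with coefficients in $D\otimes D$}\label{flatsection}
In this section $\F$ is any field and $G$ is finitely generated and residually torsion-free nilpotent. Tensor products are over $\F$ and carry the diagonal action, with $G$ acting on $D$ by left multiplication.

\begin{proposition}\label{flat}
For every left $\F G$-module $U$ and every $j>0$,
\[
H_j(G;D\otimes U\otimes D)=0.
\]
\end{proposition}

The idea is to expand a non-bounding cycle in one variable at a time. At each stage one of its coefficients is again a non-bounding cycle. After finitely many stages the left tensor factors lie in the group ring, where every cycle bounds.

\subsection*{Setup}
Choose a central series $G=G_0>G_1>\cdots$, finite or infinite, with infinite cyclic quotients and trivial intersection. Let $t_i\in G_i$ generate $G_i/G_{i+1}$. Call $g\in G_i-G_{i+1}$ positive if it is congruent mod $G_{i+1}$ to a positive power of $t_i$. This is a bi-order on $G$, and it descends to each $G/G_i$.

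Let $D_i\subset\F((G_i))$ be the skew field generated by $\F G_i$. It is normalized by $G$. The twisted Laurent polynomial ring $D_{i+1}[t_i^{\pm1}]$ is a left and right Ore domain, so $D_i$ is its skew field of fractions, and
\begin{equation}\label{laurent}
D_i\subset D_{i+1}((t_i)).
\end{equation}
The finite sums $\sum d_gg$ with $d_g\in D_i$ and $g\in G$ form a ring $R_i$, graded by $G/G_i$. We have $D=R_0\supset R_1\supset\cdots\supset\F G$.

\subsection*{Supports}
A sequence in $G$ is \emph{Cauchy} if it is eventually constant modulo each $G_i$. Say that a subset of $G$ is \emph{tame} if it is well-ordered and contains no Cauchy sequence of distinct elements. Since $\bigcap G_i=1$, every Cauchy sequence in a tame set is eventually constant.

\begin{lemma}\label{tame}
Every element of $D$ has tame support.
\end{lemma}
\begin{proof}
We check that the series with tame support form a skew field. Finite unions of tame sets are tame. Inverses in $\F((G))$ are given by geometric series, so it remains to consider the product $SS'$ of two tame sets, and the semigroup generated by a tame set $S$ of elements $>1$. Both are well-ordered, by the usual construction of $\F((G))$.

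Suppose one of them contains a Cauchy sequence $w_1,w_2,\dots$ of distinct elements, and write each $w_l$ as a word of the appropriate kind. After passing to a subsequence, $w_{l+1}$ is obtained from $w_l$ by increasing some letters and, in the semigroup case, inserting letters from $S$. For products this follows from well-ordering, and for the semigroup it is Higman's lemma \cite{higman}.

Fix $i$. For large $l$ we have $w_l=w_{l+1}$ in the bi-ordered group $G/G_i$. Therefore the inserted letters lie in $G_i$, and the other letters are unchanged mod $G_i$. In the semigroup case $S$ is tame and does not contain $1$, so it misses some $G_i$, and eventually nothing is inserted. From then on, the letters in each position form a Cauchy sequence in a tame set. So they are eventually constant, which is a contradiction.
\end{proof}

\subsection*{Expanding cycles}
Since $D$ does not depend on the order, $g\mapsto g^{-1}$ extends to an anti-automorphism of $D$. So we may let $g$ act on the first copy of $D$ in Proposition \ref{flat} by right multiplication by $g^{-1}$. Let $C_*$ be a free resolution of $U$, with a chosen basis, and put
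\[
E_*(R_i)=(R_i\otimes C_*\otimes R_i)_G.
\]
The complex $E_*(D)$ computes the homology we want. Each $E_j(R_i)$ is a direct sum of copies $R_i\otimes e\otimes R_i$ of $R_i\otimes R_i$, one for each basis element $e$. The differential is determined by that of $C_*$ and the relation
\begin{equation}\label{relation}
a\otimes ge\otimes b=ag\otimes e\otimes g^{-1}b.
\end{equation}
Multiplying $a$ on the left and $b$ on the right makes $E_*(R_i)$ a complex of $R_i$-bimodules, and $E_*(R_{i+1})$ is a subcomplex.

For $a\in R_i$ and $u\in G/G_{i+1}$, let $a_u$ be the restriction of the series $a$ to the coset $u$. By \eqref{laurent}, $a_u\in R_{i+1}$. For $q\in G/G_{i+1}$ define
\[
(a\otimes e\otimes b)_q=\sum_{uv=q}a_u\otimes e\otimes b_v.
\]
The sum is finite, because $a$ and $b$ have well-ordered supports in $G/G_{i+1}$. Relation \eqref{relation} preserves the product $uv$, so $c\mapsto c_q$ is a chain map $E_*(R_i)\to E_*(R_{i+1})$.

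\begin{lemma}\label{expand}
Let $c\in E_j(R_i)$ be a cycle. If every $c_q$ is a boundary in $E_*(R_{i+1})$, then $c$ is a boundary in $E_*(R_i)$.
\end{lemma}
\begin{proof}
Clearing denominators on both sides gives non-zero $s,s'\in D_{i+1}[t_i^{\pm1}]$ with $scs'\in E_j(R_{i+1})$. This chain is the sum of finitely many components
\[
(scs')_q=\sum_{uvw=q}s_u\,c_v\,s'_w,
\]
each of which is a finite sum of boundaries. So $scs'$ is a boundary. Since $s$ and $s'$ are invertible in $R_i$, so is $c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
Suppose $j>0$ and $c^0\in E_j(R_0)$ is a non-bounding cycle. Lemma \ref{expand} gives non-bounding cycles $c^i\in E_j(R_i)$, each a component of the previous one. Write $c^0$ as a finite sum of terms $a\otimes e\otimes b$. Then $c^i$ is a finite sum of such terms with $a$ in a finite set $\mathcal A_i$, and each member of $\mathcal A_{i+1}$ is the restriction of a member of $\mathcal A_i$ to a coset of $G_{i+1}$.

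We claim that $\mathcal A_i\subset\F G$ for some $i$. This is clear if the central series is finite. If it is infinite and the claim fails, K\"onig's lemma gives nested infinite sets $S_0\supset S_1\supset\cdots$, where $S_0$ is the support of an element of $D$ and $S_i$ lies in one coset of $G_i$. Picking distinct elements $g_i\in S_i$ contradicts Lemma \ref{tame}.

So some $c^i$ lies in the subcomplex $(\F G\otimes C_*\otimes R_i)_G\cong C_*\otimes R_i$. This complex is exact in positive degrees, so $c^i$ bounds, which is a contradiction.
\end{proof}

\section{Proof of the vanishing theorem}
We will show that the $p$-th external power of a low degree class vanishes equivariantly on the fat diagonal of $M^p$, and that Smith theory forbids this unless the class is zero.

\subsection*{Cohomology of $M$}
Passing to a finite cover, assume that $M$ is orientable and $G=\pi_1M$ is residually torsion-free nilpotent. Let $D=D_{\F_pG}$. The dimension of $H^k(M;D)$ is $b_k^{(2)}(M;\F_p)$, and by Poincar\'e duality it is also $b_{n-k}^{(2)}(M;\F_p)$. Since $G\neq1$, we have $H^0(M;D)=0$.

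Suppose the theorem fails, and let $k\geq1$ be the least degree with $H^k(M;D)\neq0$. Then
\begin{equation}\label{range}
n\geq m(k-1)+3\qquad\text{for }2\leq m\leq p.
\end{equation}
Since $M$ is aspherical, Poincar\'e duality and Proposition \ref{flat} give
\begin{equation}\label{powers}
H^j(M;D^{\otimes m})\cong H_{n-j}(G;D^{\otimes m})=0\qquad\text{for }j<n,\ m\geq2.
\end{equation}

\subsection*{Cohomology of the fat diagonal}
Given positive weights $m_1,\dots,m_s$ with sum $p$, put the local system $D^{\otimes m_1}\boxtimes\cdots\boxtimes D^{\otimes m_s}$ on $M^s$. For a simple graph $\Gamma$ on $\{1,\dots,s\}$, let $\Delta_\Gamma\subset M^s$ be the union of the diagonals $\Delta_e=\{x_a=x_b\}$ over the edges $e=ab$. Note that $\Delta_e$ is a copy of $M^{s-1}$, with the weights $m_a$ and $m_b$ replaced by their sum.

\begin{lemma}\label{diagonal}
If $\Gamma$ has at least one edge, then the cohomology of $\Delta_\Gamma$ with these coefficients vanishes in degrees $\leq p(k-1)+s$.
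\end{lemma}
\begin{proof}
We induct on the number of edges, for all $s$ and all weights at once. A factor $M$ of weight $m=1$ has no cohomology below degree $k=m(k-1)+1$. By \eqref{range} and \eqref{powers}, a factor of weight $m\geq2$ has none below degree $m(k-1)+3$. The product $\Delta_e$ has $s-1$ factors, at least one of which has weight $\geq2$. By the K\"unneth formula, it has no cohomology below degree $p(k-1)+(s-1)+2$. This settles the case of one edge.

If $\Gamma$ has further edges, then $\Delta_\Gamma=\Delta_{\Gamma-e}\cup\Delta_e$, and the intersection of the two pieces is $\Delta_{\Gamma/e}\subset M^{s-1}$. Here $\Gamma/e$ is the simple graph obtained by contracting $e$, and it has at least one edge. The Mayer--Vietoris sequence
\[
H^{j-1}(\Delta_{\Gamma/e})\to H^j(\Delta_\Gamma)\to H^j(\Delta_{\Gamma-e})\oplus H^j(\Delta_e)
\]
completes the induction.
\end{proof}

Take $s=p$ and the complete graph. Then $\Delta=\Delta_\Gamma$ is the fat diagonal, the local system is $\mathcal D=D^{\boxtimes p}$, and $H^{\leq pk}(\Delta;\mathcal D)=0$. The group $\Z/p$ acts on $M^p$, $\Delta$ and $\mathcal D$ by cyclically permuting the factors. The spectral sequence for equivariant cohomology gives
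\begin{equation}\label{eqvanish}
H^{pk}_{\Z/p}(\Delta;\mathcal D)=0.
\end{equation}

\subsection*{The external power}
Only \eqref{powers} and the choice of $k$ went into \eqref{eqvanish}, so we may replace $M$ by a homotopy equivalent finite simplicial complex. Let $C^*=C^*(M;D)$, viewed as a complex of $\F_p$-vector spaces. The cellular cochain complex of $M^p$ with coefficients in $\mathcal D$ is $(C^*)^{\otimes p}$.

Let $u\in C^k$ represent a non-zero class. The cocycle $u^{\otimes p}$ is $\Z/p$-invariant, because $(-1)^{p-1}=1$ in $\F_p$. So it defines a class
\[
P(u)\in H^{pk}_{\Z/p}(M^p;\mathcal D).
\]
Choose a chain map $\lambda$ from $C^*$ to a copy of $\F_p$ in degree $k$, with $\lambda(u)=1$. Then $\lambda^{\otimes p}$ is equivariant and sends $u^{\otimes p}$ to $1$, which is non-zero in the Tate group $\widehat H^0(\Z/p;\F_p)$. Hence $P(u)$ has non-zero image in equivariant Tate cohomology.

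Subdivide $M^p$ equivariantly so that $\Delta$ is a subcomplex. The action is free away from $\Delta$, so the relative cochains form a bounded complex of free $\F_p[\Z/p]$-modules. Therefore restriction is an isomorphism
\[
\widehat H^{pk}_{\Z/p}(M^p;\mathcal D)\cong\widehat H^{pk}_{\Z/p}(\Delta;\mathcal D),
\]
as in \cite[VII.10]{brown}. But $P(u)$ restricts to zero by \eqref{eqvanish}. This contradiction proves the vanishing theorem.

\section{Remarks}
\subsection*{Characteristic two}
For $p=2$ the inequality is $n>2k$. So the theorem includes the $\F_2$-Singer conjecture for this class of groups, which is discussed for Coxeter groups in \cite{reflections}, and hence also the rational one. In particular, the condition on the degree in \cite{branched} can be dropped.

\subsection*{Low dimensions}
For $k=1$ the inequality does not involve $p$. So, for our class of groups, the $\F_p$-Singer conjecture holds in dimensions $\leq4$ for all primes. (The rational conjecture in dimension four was proved for right-angled Coxeter groups in \cite{do}, and a proof for all groups is given in \cite{four}.) For $p=3$, the two theorems show that it also holds in dimension $6$, and fails in dimension $7$ and all dimensions $\geq9$. Dimensions $5$ and $8$ are instances of the borderline case.

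\subsection*{Torsion growth}
Let $M$ be given by the existence theorem, with $2k<n$, and take a residual chain of finite regular covers. The rational Betti numbers in degree $k$ grow sublinearly, by the case $p=2$ and L\"uck approximation \cite{luck}. The $\F_3$-Betti numbers grow linearly. By the universal coefficient theorem, the torsion in $H_{k-1}\oplus H_k$ grows exponentially. Here $k$ can be as small as $(n+2)/3$.

\section{Thickening complexes with odd torsion}
To prove the existence theorem, we need manifold models of small dimension for complexes whose high dimensional cohomology is odd torsion. We lower the dimension one step at a time, as in the metastable embedding and compression theorems of Connolly--Williams \cite{cw} and Klein \cite{klein}. Each step involves a choice, and dividing by two lets us choose so that the next step is unobstructed.

\subsection*{Setup}
An \emph{$m$-thickening} of a finite connected complex $X$ is a compact smooth $m$-manifold $N$ with connected boundary and $\pi_1\partial N\cong\pi_1N$, together with a simple homotopy equivalence $X\to N$. We use Wall's embedding theorem \cite{wall}: if $\dim X=d\leq m-3$ and $m\geq6$, then any $(2d-m+1)$-connected map from $X$ to an $m$-manifold is homotopic to a map which makes some codimension zero submanifold a thickening of $X$.

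\begin{proposition}\label{thicken}
Let $X$ be a finite aspherical complex of dimension $d$ with fundamental group $G$, and let $p$ be odd. Suppose that $C^*_c(\wt X;\Z[1/p])$ is equivariantly chain homotopy equivalent to a complex of projective modules in degrees $\leq c$. Then $X$ has an $n$-thickening whenever
\[
n\geq\max\{2c,\ \tfrac32d+1,\ d+3,\ 6\}.
\]
\end{proposition}

The proof takes the rest of this section. Put $Z=(\wt X\times\wt X)/G$. This is a $2d$-dimensional complex with $C_c^*(Z)=(C_c^*(\wt X)\otimes_\Z C_c^*(\wt X))_G$. So the hypothesis gives
\begin{equation}\label{torsion}
H^j_c(Z;\Z)[1/p]=0\qquad\text{for }j>2c.
\end{equation}

\subsection*{The collapse map}
Let $N$ be a parallelized $m$-thickening of $X$, with the metric in which the framing is orthonormal. Let $N_0$ be the complement of an open boundary collar, and fix a small $\varepsilon>0$. For $x\in\wt N$ and $y\in\wt N_0$, define $\theta(x,y)\in S^m=\R^m\cup\infty$ as follows. If $d(x,y)\geq\varepsilon$ it is $\infty$. Otherwise, take the velocity at the midpoint of the short geodesic $[0,1]\to\wt N$ from $y$ to $x$, read it in the framing, and apply a fixed radial homeomorphism from the open $\varepsilon$-ball to $\R^m$.

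The space $Z_N=(\wt N_0\times\wt N_0)/G$ is properly homotopy equivalent to $Z$. The map $\theta$ defines a point $\theta_N$ in the space $\mathcal M=\Map_c(Z_N,S^m)$ of maps which equal $\infty$ outside a compact set. We say $N$ is \emph{good} if $\theta_N$ can be joined in $\mathcal M$ to the constant map.

A regular neighborhood of $X$ in $\R^m$ is good for $m>2d$, because $\dim Z=2d$. So it is enough to prove the following. \emph{If $X$ has a good $m$-thickening $N$ with $m\geq n+1$, then it has an $(m-1)$-thickening, which can be taken to be good if $m\geq n+2$.}

\subsection*{A symmetric null-homotopy}
The involution $(\tau f)(x,y)=-f(y,x)$ of $\mathcal M$ fixes both $\theta_N$ and the constant map. So it acts on the non-empty set $\mathcal H$ of homotopy classes of paths between them.

\begin{lemma}\label{fixed}
If $m\geq n+2$, then $\tau$ has a fixed point in $\mathcal H$.
\end{lemma}
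\begin{proof}
The set $\mathcal H$ is a torsor for $\pi_1\mathcal M$, compatibly with $\tau$. Since $2d+1\leq2m-2$, this group is the compactly supported stable cohomotopy group $\pi_c^{m-1}(Z)$. It has a finite filtration by subquotients of the groups $H^j_c(Z;\pi^s_{j-m+1})$ with $j\geq m-1>2c$. By \eqref{torsion} and the universal coefficient theorem, it is an abelian $p$-group, and hence uniquely $2$-divisible. Pick $h\in\mathcal H$ and write $\tau h=h+a$. Then $\tau a=-a$, so $h+a/2$ is fixed.
\end{proof}

\subsection*{Realizing null-homotopies}
A homotopy in $N$ from the inclusion of $N_0$ to a map into $\partial N$ gives an element of $\mathcal H$, by moving the first variable of $\theta$.

\begin{lemma}\label{realize}
If $m\geq n+1$, then for each $h\in\mathcal H$ there is an $(m-1)$-thickening $N'$ and a splitting $N\cong N'\times[0,1]$, such that $h$ is given by pushing $N_0$ into $N'\times1$.
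\end{lemma}
\begin{proof}
Let $F=\partial\wt N$. It is simply connected, and $\wt H_i(F)\cong H_c^{m-i-1}(\wt N)$, so it is $(m-d-2)$-connected. Since $\wt N$ is contractible, $\wt N/F\simeq\Sigma F$. Consider the equivariant map
\[
\wt N/F\to\mathcal C:=\Map_c(\wt N_0,S^m),\qquad x\mapsto\theta(x,\cdot).
\]
Write $Q=\Omega^\infty\Sigma^\infty$. Poincar\'e duality for framed manifolds in stable homotopy \cite{atiyah} says that the induced map $Q(\wt N/F)\to\Map_c(\wt N_0,QS^m)$ is a weak equivalence. By the Freudenthal theorem, $\Sigma F\to Q\Sigma F$ is $(2m-2d-1)$-connected and $\mathcal C\to\Map_c(\wt N_0,QS^m)$ is $(2m-d-1)$-connected. So $\wt N/F\to\mathcal C$ is $(2m-2d-1)$-connected.

Now form two fibrations over $N_0$. Over the image of $x\in\wt N_0$, the fiber of the first consists of paths in $\wt N$ from $x$ to $F$. The fiber of the second consists of paths in $\mathcal C$ from $\theta(x,\cdot)$ to the constant map. Sections of the first are homotopies of $N_0$ into $\partial N$, and sections of the second are null-homotopies of $\theta_N$. The first fibration maps to the second, and on fibers this map is equivalent to
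\[
F\to\Omega\Sigma F\to\Omega\mathcal C.
\]
It is $(2m-2d-3)$-connected. We have $2m\geq3d+4$, so this number exceeds $d$. Since $N_0\simeq X$, the class $h$ therefore comes from a homotopy of $N_0$ to a map $s:N_0\to\partial N$.

The inclusion $\partial N\to N$ is an isomorphism on $\pi_i$ for $i\leq m-d-2$, so $s$ is $(m-d-2)$-connected. Using $2m\geq3d+4$ again,
\[
m-d-2\geq2d-(m-1)+1.
\]
By Wall's theorem, we can homotope $s$ into an $(m-1)$-thickening $N'\subset\partial N$ of $X$. The inclusion $N'\to N$ is a simple homotopy equivalence. By van Kampen's theorem, the closure of $\partial N-N'$ also has fundamental group $G$. So the $s$-cobordism theorem gives $N\cong N'\times[0,1]$ with $N'=N'\times1$. Finally, any two homotopies of $N_0$ into $N'\times1$ are homotopic through such homotopies, because $N'\times 1$ is a deformation retract.
\end{proof}

\subsection*{The inductive step}
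Lemma \ref{realize} already gives an $(m-1)$-thickening. If $m\geq n+2$, apply it to the fixed point $h$ of Lemma \ref{fixed}. We show that the resulting $N'$ is good.

Since $d<m-1$, the framing of $N$ can be deformed to the product of a framing of $N'$ with the unit vector field on $[0,1]$. We can also deform $N_0$, and the $\varepsilon$-ball used to define $\theta$, to products. These changes move $\theta_N$ through $\tau$-invariant maps, so the null-homotopy given by pushing upwards remains $\tau$-invariant up to homotopy. We now have
\[
\theta((x,u),(y,v))=\theta_{N'}(x,y)\wedge\sigma(u-v),
\]
where $\sigma:\R\to S^1=\R\cup\infty$ is an odd map collapsing the complement of a small interval. The class $h$ is represented by the path $h_+$, where
\[
h_\pm(r)=\theta_{N'}(x,y)\wedge\sigma(u-v\pm r),\qquad0\leq r\leq\infty.
\]
The formula for $\tau$ gives $\tau h_+=h_-$. So the loop formed by $h_-$ and $h_+$ is null-homotopic. Restricted to $u=v=\frac12$, this loop is the suspension of $\theta_{N'}$. Suspension is injective here, because $2d\leq2(m-1)-2$. Therefore $\theta_{N'}$ is null-homotopic, and Proposition \ref{thicken} follows.

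\section{Proof of the existence theorem}
Fix an odd prime $p$. We build a complex with $\F_p$-homology growth in the top degree, thicken it using Proposition \ref{thicken}, and close up the thickening by reflections.

\subsection*{The complex}
We use products of a three dimensional version of the building in \cite{aos}. The use of a Moore space to make cohomological dimension depend on the coefficients goes back to Bestvina and Mess \cite{bm}.

Let $L$ be a flag triangulation of a disk attached to a circle by a map of degree $p$. So $H^2(L;\Z)=\Z/p$ and $H_2(L;\F_p)=\F_p$. Let $v$ be the number of vertices of $L$, and let $T$ be the cone on $q>v$ points, which we call leaves. Let $Y\subset T^v$ be the set of points whose non-leaf coordinates form a (possibly empty) simplex of $L$. This is a three dimensional cube complex. Take the right-angled Artin group generated by the edges of the $v$ copies of $T$, in which edges from adjacent copies commute. Since $L$ is flag, $Y$ is nonpositively curved and maps by a local isometry to the Salvetti complex of this group. So $Y$ is aspherical and special.

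A \emph{chamber} is the union of the cubes at a vertex all of whose coordinates are leaves. It is a cone on $L$, and each $3$-cube lies in exactly one chamber. For each vertex $s$ of $L$, a chamber has a contractible \emph{face}, where the $s$-coordinate is the cone point of $T$. Each face is shared by $q$ chambers.

\begin{lemma}\label{building}
We have $H^3_c(\wt Y;\Z[1/p])=0$ and $b_3^{(2)}(Y;\F_p)>0$.
\end{lemma}
\begin{proof}
A square containing the apex of a chamber lies only in cubes of that chamber. Using just the coboundaries of these squares shows that $H^3_c(\wt Y;\Z)$ is a quotient of a direct sum of copies of $H^2(L;\Z)=\Z/p$. This gives the first claim.

A generator of $H_2(L;\F_p)$ gives a non-zero $3$-chain in each chamber. Its boundary is a sum of chains in the faces, and the chain in a face is the same for all $q$ chambers containing it. So a $D$-linear combination of these $3$-chains is a cycle as soon as it satisfies one linear equation for each face. There are $q^v$ chambers and $vq^{v-1}<q^v$ faces, which gives the second claim.
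\end{proof}

Given an even $d\geq4$, write $d=3j+e$ with $0\leq e\leq2$, and let
\[
X=Y^j\times(S^1\vee S^1)^e.
\]
This is a special cube complex of dimension $d$. The skew fields of the factors of a product commute inside the skew field of the product, so our Betti numbers satisfy the K\"unneth formula. Hence $b_d^{(2)}(X;\F_p)>0$.

By Lemma \ref{building}, the last map in $C_c^*(\wt Y;\Z[1/p])$ is onto a free module, so it splits off. Therefore Proposition \ref{thicken} applies to $X$ with $c=2j+e\leq(2d+2)/3$. For $d\geq 4$, each of $2c$, $d+3$ and $6$ is at most $\frac32d+1$. We conclude that
\begin{equation}\label{model}
X\text{ has a thickening of dimension }\tfrac32d+1.
\end{equation}

\subsection*{The reflection group}
Next we check that the reflection trick keeps us in the right class of groups. Write $W_K$ for the right-angled Coxeter group of a flag complex $K$.

\begin{lemma}\label{embed}
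Suppose a special group $G$ acts freely and cocompactly on a locally finite flag complex $K$. Then $W_K\rtimes G$ has a finite index subgroup which embeds in a right-angled Artin group.
\end{lemma}
\begin{proof}
Let $G=\pi_1B$, where $B$ is a compact special cube complex. Map the vertices of $K$ equivariantly to vertices of $\wt B$. For a vertex $s$ of $K$, let $B_s\subset\wt B$ be the cubical convex hull of the images of $s$ and its neighbors. It is a finite complex, and $B_s$ meets $B_t$ when $s$ and $t$ are adjacent.

The group $G$ is residually finite and its hyperplane stabilizers are separable \cite{hw}. So, after passing to a finite index subgroup, we may assume:
\begin{enumerate}
\item a hyperplane dual to an edge leaving $B_s$ is never in the $G$-orbit of a hyperplane crossing $B_s$;
\item distinct vertices $t,t'$ are in different $G$-orbits if $B_t$ and $B_{t'}$ meet a common $B_s$.
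\end{enumerate}
Let $A$ be the right-angled Artin group generated by the hyperplanes of $B$. Then $G<A$, and $\wt B$ is a convex subcomplex of the universal cover of the Salvetti complex \cite{hw}. Let $A_s<A$ be generated by the labels of the edges of $B_s$. It depends only on the orbit $[s]$. The vertices of $B_s$ lie in a single coset $C_s$ of $A_s$, which spans a convex subcomplex. By convexity and condition 1, this subcomplex meets $\wt B$ exactly in $B_s$. The Helly property now shows that if $C_s$ meets $C_t$, then $B_s$ meets $B_t$.

Let $K'$ be the flag complex whose vertices are the pairs $([s],C)$ with $C\in A/A_s$. Two pairs are joined if the orbits have adjacent representatives and the cosets intersect. By the previous paragraph and condition 2, $s\mapsto([s],C_s)$ embeds $K$ equivariantly as a full subcomplex of $K'$. Hence $W_K\rtimes G<W_{K'}\rtimes A$.

The last group is obtained from $A$ by adjoining one involution for each orbit $[s]$, which commutes with $A_s$ and with the involutions of adjacent orbits. So it is a finite graph product of copies of $\Z$ and $\Z/2$. It embeds in a finitely generated right-angled Coxeter group, and hence virtually embeds in a right-angled Artin group.
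\end{proof}

\subsection*{Closing up}
The following argument is the one used in \cite{os,aos}.

\begin{lemma}\label{close}
Let $N$ be a compact aspherical PL manifold with special fundamental group and $b_d^{(2)}(N;\F_p)>0$. Then there is a closed aspherical manifold $M$ with $\dim M\leq\dim N$ and $b_d^{(2)}(M;\F_p)>0$, whose fundamental group embeds in a right-angled Artin group.
\end{lemma}
\begin{proof}
We may assume that $N$ has the least dimension among manifolds satisfying the hypotheses, and that its boundary is non-empty. Take a flag triangulation of $\partial N$ with vertices $s_1,\dots,s_r$, and use the dual cells as mirrors. The Davis reflection trick \cite[Chapter 11]{davis} gives a closed aspherical manifold $M=((\Z/2)^r\times N)/\!\sim$ which retracts to $N$. Its fundamental group has finite index in $W_{\partial\wt N}\rtimes\pi_1N$. By Lemma \ref{embed}, some finite cover $M'$ has fundamental group contained in a right-angled Artin group. Let $D=D_{\F_p\pi_1M'}$, and use primes to denote preimages in $M'$.

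Let $M_i\subset M$ be the union of the copies of $N$ indexed by $\langle s_1,\dots,s_i\rangle$. Then $M_0=N$, $M_r=M$, and $M_{i+1}$ is the double of $M_i$ along the union $P_i$ of its $s_{i+1}$-mirrors. A component of $P_i$ is obtained by reflecting a dual cell in some of its faces. It is a compact, aspherical, $\pi_1$-injective hypersurface with possibly empty boundary. Its fundamental group is the commutator subgroup of a right-angled Coxeter group, which is special.

By minimality of the dimension, $H_d(P_i';D)=0$. The Mayer--Vietoris sequence then shows that each map $H_d(M_i';D)\to H_d(M_{i+1}';D)$ is injective. Since $H_d(M_0';D)\neq0$, the manifold $M'$ has the required properties.
\end{proof}

\subsection*{Conclusion}
Applying Lemma \ref{close} to \eqref{model} gives a closed aspherical manifold $M$ of dimension at most $\frac32d+1$ with $b_d^{(2)}(M;\F_p)>0$. This is the second assertion of the existence theorem.

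Now let $p=3$ and $2k\leq n\leq3k-2$. If $n=2k$, take a product of closed orientable hyperbolic surfaces. Otherwise, put $l=n-2k+2$, so that $3\leq l\leq k$, and construct $M$ as above with $d=2l-2$. Its dimension $n_0$ is at most $3l-2$, and $b^{(2)}_{n_0-d}(M;\F_3)>0$ by duality. The vanishing theorem gives
\[
n_0\leq3(n_0-d-1)+2,
\]
that is, $2n_0\geq6l-5$. So $n_0=3l-2$ and $b_l^{(2)}(M;\F_3)>0$. The product of $M$ with $k-l$ closed orientable hyperbolic surfaces has dimension $n$, and its fundamental group embeds in a right-angled Artin group. By the K\"unneth formula, its $k$-th $L^2$-Betti number over $\F_3$ is positive. This proves the existence theorem.

\begin{remark}
For $p=3$ and even $j\geq2$, the same argument shows that the least dimension of a compact PL manifold homotopy equivalent to $Y^j$ is exactly $\frac92j+1$.
\end{remark}

\end{document}
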